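\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\me}[3]{\langle #1|#2|#3\rangle}

\begin{document}

\title[Perron--Frobenius positivity and real Bethe roots]{Perron--Frobenius positivity, real Bethe roots, and the $SU(N)$ antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_L$ be the Hamiltonian of the $SU(N)$ Heisenberg antiferromagnet on a ring of $L$ sites. Sutherland computed its ground state energy in 1975 under two hypotheses: that the ground state belongs to a real solution of the nested Bethe equations with consecutive quantum numbers, and that these roots fill the real line with a density as $L\to\infty$.

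We prove both hypotheses, for every $N$ and for $L$ divisible by $N$, and deduce Sutherland's formula. We then determine the free energy of the associated vertex model. For $N=3$ this proves Baxter's formula of 1970 for the growth rate of the number of four-colourings of the triangular lattice.

Rigorous results of this kind were available for $N=2$. Our starting point is the Perron--Frobenius argument by which Lam and Rietsch located the positive points in the spectrum of a quantum cohomology ring.
\end{abstract}
\maketitle

\section{Introduction}

Let $N\ge 2$, and let $P_{ij}$ be the operator on $(\C^N)^{\otimes L}$ which exchanges the factors $i$ and $j$. The $SU(N)$ antiferromagnet is the Hamiltonian
$$
H_L=P_{12}+P_{23}+\dots+P_{L-1,L}+P_{L,1}.
$$
We write $E_L$ for its least eigenvalue. Sutherland \cite{Sut} used the nested Bethe ansatz to derive the formula
\begin{equation}\label{e:Suth}
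\lim_{L\to\infty}\frac{E_L}{L}=1-\frac2N\Bigl(\psi(1)-\psi\bigl(\tfrac1N\bigr)\Bigr),\qquad \psi=\Gamma'/\Gamma .
\end{equation}
The ansatz expresses eigenvalues through the solutions of a system of algebraic equations, but it does not say which solution gives the ground state. The derivation of \eqref{e:Suth} postulates that it is a real solution with consecutive quantum numbers, and that its roots condense to a density on the whole line. Hypotheses of the same kind underlie the solution of the anisotropic chain \cite{BVV} and Baxter's enumeration of the four-colourings of the triangular lattice \cite{Bax70}.

For $N=2$ these questions go back to Yang and Yang \cite{YY}. Condensation was proved by Kozlowski \cite{Koz}, and the identification of the leading eigenvalue of the six-vertex model is carried out in \cite{DGHMT,DKKMT}. Goldbaum \cite{Gol} treated the half-filled Hubbard model. For $N\geq 3$, Mukhin, Tarasov and Varchenko \cite{MTV} proved that the Bethe equations, in Wronskian form, describe the whole spectrum, but their theorem does not single out the ground state. To our knowledge neither the two hypotheses, nor \eqref{e:Suth}, nor Baxter's formula had been proved for $N\ge3$.

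Our first main theorem (Theorem \ref{t:finite}) proves the first hypothesis for every $N$ and every length $L$ divisible by $N$. It covers the isotropic chain and its deformation with parameter $0<q<1$. Our second main theorem (Theorem \ref{t:limit}) proves the second hypothesis for the isotropic chain, and with it \eqref{e:Suth}. Our third (Theorem \ref{t:free}) gives the free energy of the corresponding vertex model. As a special case, the number of proper four-colourings of an $n\times n$ rhombus in the triangular lattice is
$$
\Bigl(\frac{3\,\Gamma(1/3)^3}{4\pi^2}\Bigr)^{n^2+O(n)}=(1.46099\ldots)^{n^2+O(n)}.
$$

The strategy comes from Lam and Rietsch \cite[Sections 9--11]{LR}, who build on \cite{Rie}. They consider a family of commuting operators with a basis in which a suitable member is nonnegative and irreducible. The Perron--Frobenius theorem selects one simple point in each fibre of the spectrum. These points form an open and closed subset of an explicit real locus, and connectedness identifies the two. In their case the real locus is the totally positive part of a centralizer, and it is connected because it is a semigroup. In our case it consists of real Bethe roots, and we do not know that it is connected. We replace it by an oval of a real algebraic curve, and show that this oval runs from $q=0$, where everything is explicit, to $q=1$. Working on an algebraic curve also deals with the possibility that the Bethe vector vanishes along the way. At $q=1$ a Casimir operator prevents roots from escaping to infinity. Condensation is then proved by a maximum principle, applied to one level of the nesting at a time.

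Several ingredients have precedents. For $N=2$, deforming the anisotropy and invoking Perron--Frobenius is the method of \cite{YY,DGHMT,DKKMT}, and positivity of a resolvent kernel is used in \cite{YY}. Following an analytic branch through its singular points is familiar from bifurcation theory \cite{BT}. The singlet argument in Lemma \ref{l:singlet} is that of Lieb and Mattis \cite{LM}, see also \cite{AL}. The upper bound for the free energy turns the inversion relations of Stroganov and Baxter \cite{Str,Bax82} into an inequality.

We do not treat the lowest states of other weight spaces, or finite-size corrections, and we do not claim that the real solution is unique.

\section{Preliminaries and notation}\label{s:prelim}

Words of length $L$ in the letters $1,\dots,N$ form an orthonormal basis of $(\C^N)^{\otimes L}$. Unless stated otherwise $L=NM$ with $M\ge1$, and $V$ is the span of the words containing each letter $M$ times. We set
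$$
n_k=(N-k)M\quad(0\le k\le N),\qquad\text{so that}\quad n_{k-1}+n_{k+1}=2n_k .
$$
The rotation $\Pi$ sends $w_1\cdots w_L$ to $w_Lw_1\cdots w_{L-1}$.

\subsection{The positive Hamiltonian}
For $0\le q\le1$ define a symmetric operator $E$ on $\C^N\otimes\C^N$ by
$$
E(aa)=0,\qquad E(ab)=ab+q\,ba,\qquad E(ba)=q\,ab+q^2\,ba\qquad(a>b).
$$
Its eigenvalues are $0$ and $1+q^2$. Let $K_q=\sum_{j\in\Z/L}E_{j,j+1}$, acting on $V$. For $q>0$ this matrix is symmetric, nonnegative and irreducible. By the Perron--Frobenius theorem its largest eigenvalue $\varepsilon(q)$ is simple, and has a unit eigenvector $\Omega_q$ with positive entries. Both depend continuously on $q\in(0,1]$, and $\Pi\Omega_q=\Omega_q$.

\subsection{The transfer matrix}
For $0<q<1$ let
$$
\check R(\zeta)=(1-q^2\zeta)+(\zeta-1)E .
$$
This is an $R$-matrix of Perk and Schultz \cite{PS}. It multiplies $aa$ by $1-q^2\zeta$. For $a\neq b$, the coefficient of $ba$ in $\check R(\zeta)(ab)$ is $q(\zeta-1)$. The coefficient of $ab$ is $(1-q^2)\zeta$ if $a>b$, and $1-q^2$ if $a<b$.

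Given $z=(z_1,\dots,z_L)$, define $T(u;z)$ on $V$ by
\begin{equation}\label{e:T}
\me{v}{T(u;z)}{w}=\sum_{c_1,\dots,c_L}\ \prod_{j=1}^L\me{v_jc_j}{\check R(u/z_j)}{c_{j-1}w_j},\qquad c_0=c_L .
\end{equation}
It is a polynomial in $u$ of degree at most $L$, and \eqref{e:T} is unchanged when $v,w,z$ are rotated together. We write $T(u)$ when all $z_j=1$.

\begin{lem}\label{l:T}
We have $T(0;z)=N(-q)^{L-M}$, and
$$
T(1)=(1-q^2)^L\,\Pi,\qquad T'(1)=(1-q^2)^{L-1}\,\Pi\,(K_q-Lq^2).
$$
\end{lem}
\begin{proof}
At $u=0$ a nonzero term of \eqref{e:T} has $c_j\ge c_{j-1}$ for all $j$. So all the $c_j$ are equal, and $v=w$. The $j$th factor is then $1$ if $w_j=c_j$ and $-q$ otherwise. The other two formulas follow from $\check R(1)=1-q^2$ and $\check R'(1)=E-q^2$.
\end{proof}

\subsection{The isotropic point}\label{s:iso}
As $q\to1$, the matrix $\check R(q^{-2s})/(1-q^2)$ tends to $(1-s)+sE$, with $E$ taken at $q=1$. Let
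$$
\hat T(s)=\lim_{q\to1}(1-q^2)^{-L}\,T(q^{-2s}).
$$
This is the transfer matrix of the following model. Colour the edges of the square lattice with $N$ colours, and give each vertex the weight
\begin{equation}\label{e:weights}
\begin{cases}
1-s&\text{if its four edges have the same colour,}\\
s&\text{if left $=$ right $\ne$ bottom $=$ top,}\\
1&\text{if left $=$ top $\neq$ bottom $=$ right,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

On words of any length let $Jw=(-1)^{\inv(w)}w$, where $\inv(w)$ counts the pairs $i<j$ with $w_i>w_j$. At $q=1$ we have
\begin{equation}\label{e:gauge}
JP_{j,j+1}J=1-E_{j,j+1}
\end{equation}
for neighbouring positions in a word. Let $t(s)=\tr_0\,(P_{0L}-s)\cdots(P_{01}-s)$, where $0$ labels an auxiliary copy of $\C^N$.

\begin{lem}\label{l:singlet}
\begin{enumerate}
\item On $V$ we have $JH_LJ=L-K_1$ and $J\hat T(s)J=(-1)^{L-M}t(s)$.
\item The ground state of $H_L$ on $(\C^N)^{\otimes L}$ is unique up to scalar. It is $J\Omega_1$, and it is $SL_N$-invariant. In particular $E_L=L-\varepsilon(1)$.
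\end{enumerate}
\end{lem}
\begin{proof}
A word in $V$ has $(c-1)M$ letters smaller than $c$ and $(N-c)M$ letters larger than $c$, and these numbers add up to $L-M$. Hence $J\Pi J=(-1)^{L-M}\Pi$ on $V$, so \eqref{e:gauge} also holds for the pair $(L,1)$. This gives the first identity. For the second, write \eqref{e:T} as a sum over $c$ of matrix entries from $cw$ to $vc$, and apply \eqref{e:gauge} to words of length $L+1$. The same count gives $\inv(cw)+\inv(vc)=\inv(w)+\inv(v)+L-M$.

Let $\Delta\in(\C^N)^{\otimes N}$ be the determinant tensor. If $w$ is a concatenation of $M$ permutations, then $\inv(w)$ is the sum of their inversion numbers plus $\binom M2\binom N2$. So the nonzero entries of $J\Delta^{\otimes M}$ all have the same sign, and $J\Omega_1$ is not orthogonal to the invariant vector $\Delta^{\otimes M}$. The orthogonal projection onto the invariants commutes with $H_L$, and $\varepsilon(1)$ is simple. Therefore $J\Omega_1$ is invariant. Finally, every irreducible $GL_N$-submodule of $(\C^N)^{\otimes L}$ meets $V$, which proves (2).
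\end{proof}

\section{The nested Bethe ansatz}\label{s:Bethe}

The formulas of this section are standard \cite{Yang,Sut,BVV,KR}, and the vector $W$ below is a form of the weight function of Tarasov and Varchenko \cite{TV}. We include proofs, since the signs matter for positivity.

\subsection{The equations}
Let $0<q<1$. For $1\le k\le N-1$ let $X_k$ be a list of $n_k$ nonzero complex numbers, the \emph{roots of level $k$}. Put $X_0=(z_1,\dots,z_L)$ and $X_N=\emptyset$. Unions of lists are taken with multiplicity. With $p_q(x,y)=(x-qy)/(y-qx)$, the Bethe equations are
\begin{equation}\label{e:BE}
\prod_{y\in X_{k-1}\cup X_{k+1}}p_q(x,y)=(-1)^{n_k-1}\prod_{y\in X_k}p_{q^2}(x,y)\qquad(x\in X_k,\ 1\le k\le N-1).
\end{equation}
Let $Q_k(u)=\prod_{x\in X_k}(1-u/x)$, and define $\Lambda=\Lambda_1+\dots+\Lambda_N$ by
\begin{equation}\label{e:Lambda}
\Lambda_k(u)=(-q)^{L-M}Q_0(u)\,
\frac{Q_{k-1}(q^{k+1}u)\,Q_k(q^{k-2}u)}{Q_{k-1}(q^{k-1}u)\,Q_k(q^{k}u)} .
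\end{equation}
In particular $\Lambda_1(u)=Q_0(q^2u)\prod_{x\in X_1}p_q(u,x)$.

Write the roots of level $k$ as $e^{i\ph^k_j}$, and $z_j=e^{i\ph^0_j}$. The odd function
$$
\theta_q(\ph)=\ph+2\sum_{m\ge1}\frac{q^m\sin m\ph}{m}
$$
satisfies $p_q(e^{i\ph},e^{i\ph'})=e^{i\theta_q(\ph-\ph')}$ and $\theta_q(\ph+2\pi)=\theta_q(\ph)+2\pi$. So \eqref{e:BE} follows from
\begin{equation}\label{e:log}
\sum_{k'=k\pm1}\sum_l\theta_q(\ph^k_j-\ph^{k'}_l)-\sum_l\theta_{q^2}(\ph^k_j-\ph^k_l)=2\pi I^k_j,
\qquad I^k_j:=j-\frac{n_k+1}2 .
\end{equation}
The $I^k_j$, $1\le j\le n_k$, are the \emph{consecutive quantum numbers}.

The isotropic equations involve lists $Y_k=(\la^k_1,\dots,\la^k_{n_k})$, with $Y_0=(0,\dots,0)$ and $Y_N=\emptyset$. With $\Theta_m(\la)=2\arctan(2\la/m)$ they read
\begin{equation}\label{e:rat}
\sum_{\mu\in Y_{k-1}\cup Y_{k+1}}\Theta_1(\la^k_j-\mu)-\sum_{\mu\in Y_k}\Theta_2(\la^k_j-\mu)=2\pi I^k_j .
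\end{equation}
The isotropic analogue of $\Lambda$ is $\hat\Lambda=(-1)^{L-M}(\hat\Lambda_1+\dots+\hat\Lambda_N)$, where
\begin{equation}\label{e:Lhat}
\hat\Lambda_k(s)=(-s)^L\prod_{\la\in Y_{k-1}}\Bigl(1+\frac1{\frac{k-1}2-s+i\la}\Bigr)
\prod_{\la\in Y_{k}}\Bigl(1-\frac1{\frac{k}2-s+i\la}\Bigr).
\end{equation}

\subsection{The Bethe vector}
For a word $w\in V$ let $A_k=\{i\mid w_i>k\}$, a set of size $n_k$. A \emph{filling} of $w$ is a choice of bijections $A_k\to X_k$, $i\mapsto x^k_i$, for $1\le k\le N-1$. We also put $x^0_i=z_i$. The weight of the filling is
\begin{equation}\label{e:U}
\prod_{k=1}^{N-1}\prod_{i\in A_k}\Biggl(\
\prod_{\substack{j\in A_{k-1}\\ j<i}}(x^k_i-qx^{k-1}_j)
\prod_{\substack{j\in A_{k-1}\\ j>i}}(x^{k-1}_j-qx^{k}_i)
\prod_{\substack{j\in A_{k}\\ j>i}}\frac{x^k_i-q^2x^k_j}{x^k_i-x^k_j}\Biggr).
\end{equation}
Let $W_w(z)$ be the sum of the weights of all fillings, and $W(z)=\sum_wW_w(z)\,w$. Put $r(\zeta)=\check R(\zeta)/(1-q^2\zeta)$.

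\begin{lem}\label{l:exchange}
As rational functions of all the variables,
$$
W(\dots,z_{i+1},z_i,\dots)=r_{i,i+1}(z_i/z_{i+1})\,W(\dots,z_i,z_{i+1},\dots).
$$
\end{lem}
\begin{proof}
We use induction on $N$, starting from $W=1$ for $N=1$. Once the roots of level $1$ have been placed, the sum over the higher levels is the Bethe vector for $N-1$ letters. It is evaluated on the subword $w|_{A_1}$, with the roots of level $1$ in the role of $z$. Write $y=z_i$ and $y'=z_{i+1}$.

If $w_i=w_{i+1}=1$, then \eqref{e:U} is symmetric in $y,y'$, as required.

Next compare words which have $a1$ and $1a$ in positions $i,i+1$, where $a>1$. Let $x$ be the root of level $1$ placed on the letter $a$. Up to a common factor symmetric in $y,y'$, the two weights are $y'-qx$ and $x-qy$. The claim follows from
\begin{align*}
(y'-q^2y)(y-qx)&=(1-q^2)y\,(y'-qx)+q(y-y')(x-qy),\\
(y'-q^2y)(x-qy')&=q(y-y')(y'-qx)+(1-q^2)y'\,(x-qy).
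\end{align*}

Finally suppose that both letters exceed $1$. Pair the placements of level $1$ which differ by exchanging the roots $x,x'$ in positions $i,i+1$. Up to a factor symmetric in $y,y'$, a pair contributes
\begin{gather*}
\Phi(x,x')\,U(x,x')+\Phi(x',x)\,U(x',x),\\
\Phi(x,x')=(y'-qx)(x'-qy)\,\frac{x-q^2x'}{x-x'} .
\end{gather*}
Here $U$ is a vector indexed by the two letters, and $U(x',x)=r(x/x')U(x,x')$ by induction. We split $U$ along the eigenspaces of $E$. On the kernel of $E$ we have $r=1$, so $U$ is symmetric, and
$$
\Phi(x,x')+\Phi(x',x)=q^2(y+y')(x+x')-q(1+q^2)(yy'+xx')
$$
is symmetric in $y,y'$. On the image of $E$ we have $r(\zeta)=(\zeta-q^2)/(1-q^2\zeta)$, so $S=(x-q^2x')U(x,x')$ is symmetric. The contribution is then $(q^2y-y')S$. Exchanging $y$ and $y'$ multiplies it by $r(y/y')$.
\end{proof}

In the next two statements we assume that all $z_j$ and all roots lie on the unit circle, that the roots within each level are distinct, and that \eqref{e:BE} holds.

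\begin{lem}\label{l:rotate}
We have
$$
W_{w}(z_1,\dots,z_L)=\prod_{x\in X_1}p_q(z_L,x)\cdot W_{\Pi w}(z_L,z_1,\dots,z_{L-1}).
$$
\end{lem}
\begin{proof}
Rotation is a bijection between the fillings of $w$ and of $\Pi w$. Let $c=w_L$, and let $\xi_k=x^k_L$ for $0\le k<c$. Only the factors of \eqref{e:U} which contain some $\xi_k$ change. The weight for $w$ divided by the weight for $\Pi w$ is
$$
\prod_{x\in X_1}p_q(\xi_0,x)\cdot\prod_{k=1}^{c-1}
\frac{\prod_{y\in X_{k-1}\cup X_{k+1}}p_q(\xi_k,y)}{(-1)^{n_k-1}\prod_{y\in X_k}p_{q^2}(\xi_k,y)} .
$$
Here we have inserted the factors $p_q(\xi_k,\xi_{k-1})p_q(\xi_{k-1},\xi_k)=1$ and $p_{q^2}(\xi_k,\xi_k)=1$. Each quotient equals $1$ by \eqref{e:BE}.
\end{proof}

\begin{prop}\label{p:eigen}
If moreover the $z_j$ are distinct, then $T(u;z)W(z)=\Lambda(u)W(z)$.
\end{prop}
\begin{proof}
The possible poles of $\Lambda$ are simple, and lie at $u=q^{-k}x$ with $x\in X_k$, $1\le k\le N-1$. Such a pole occurs only in $\Lambda_k$ and $\Lambda_{k+1}$. The two residues cancel if
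$$
\frac{Q_{k-1}(x/q)\,Q_{k+1}(x/q)}{Q_{k-1}(qx)\,Q_{k+1}(qx)}=-\frac{Q_k(x/q^2)}{Q_k(q^2x)} .
$$
This is \eqref{e:BE}, because $(1-x/qy)/(1-qx/y)=-p_q(x,y)/q$ and $n_{k-1}+n_{k+1}=2n_k$. So $\Lambda$ is a polynomial of degree at most $L$, and it suffices to check the assertion at $u=0,z_1,\dots,z_L$.

At $u=0$ it holds by Lemma \ref{l:T}. At $u=z_1$ the first factor in \eqref{e:T} is scalar, and the others move $z_1$ past $z_2,\dots,z_L$. By Lemmas \ref{l:exchange} and \ref{l:rotate},
$$
\bigl(T(z_1;z)W(z)\bigr)_v=Q_0(q^2z_1)\,W_{v_2\cdots v_Lv_1}(z_2,\dots,z_L,z_1)=\Lambda_1(z_1)\,W_v(z).
$$
Also $\Lambda_k(z_1)=0$ for $k\geq2$. The points $z_2,\dots,z_L$ follow by rotation, using Lemma \ref{l:rotate} again.
\end{proof}

\section{Main results}

From now on all $z_j=1$ unless stated otherwise, so that $\ph^0_j=0$. A solution of \eqref{e:log} or \eqref{e:rat} is \emph{ordered} if it is real and the roots of each level increase strictly with $j$.

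\begin{thm}\label{t:finite}
Let $N\ge2$, $M\ge1$ and $L=NM$.
\begin{enumerate}
\item For $0<q<1$ the equations \eqref{e:log} have an ordered solution with all $|\ph^k_j|<\pi$ such that $T(u)\Omega_q=\Lambda(u)\Omega_q$ and
\begin{equation}\label{e:energy}
\varepsilon(q)=\sum_{j=1}^{n_1}\frac{(1-q^2)^2}{1-2q\cos\ph^1_j+q^2}.
\end{equation}
\item The equations \eqref{e:rat} have an ordered solution such that $\hat T(s)\Omega_1=\hat\Lambda(s)\Omega_1$ and
$$
E_L=L-\sum_{j=1}^{n_1}\frac1{(\la^1_j)^2+1/4}.
$$
\end{enumerate}
\end{thm}

\begin{thm}\label{t:limit}
For each $M$ choose any ordered solution of \eqref{e:rat}. As $M\to\infty$, the measure $L^{-1}\sum_j\delta_{\la^k_j}$ converges weakly to
$$
\rho_k(\la)\,d\la=\frac1N\,\frac{\sin(\pi k/N)}{\cosh(2\pi\la/N)-\cos(\pi k/N)}\,d\la\qquad(1\le k\le N-1).
$$
Sutherland's formula \eqref{e:Suth} holds, with $L$ running over all integers.
\end{thm}

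Let $Z_{m,n}(s)$ be the partition function of the weights \eqref{e:weights} on an $m\times n$ block of vertices. The sum is over all colourings of the edges meeting the block, including the $2(m+n)$ boundary edges. Put
$$
\kappa(s)=N\,\frac{\Gamma\bigl(1+\frac{1-s}N\bigr)\,\Gamma\bigl(1+\frac sN\bigr)}{\Gamma\bigl(\frac{1+s}N\bigr)\,\Gamma\bigl(1-\frac sN\bigr)} .
$$

\begin{thm}\label{t:free}
For all $m,n\geq1$ and $0\le s\le1$,
$$
\kappa(s)^{mn}\le Z_{m,n}(s)\le N^{2(m+n)}\kappa(s)^{mn}.
$$
\end{thm}

Let $C_n$ be the number of proper four-colourings of the graph on $\{0,\dots,n\}^2$ with edges in the directions $(1,0)$, $(0,1)$ and $(1,-1)$.

\begin{cor}\label{c:Baxter}
With $B=3\,\Gamma(1/3)^3/4\pi^2$ we have $4B^{n^2}\le C_n\le 4\cdot81^nB^{n^2}$.
\end{cor}

\section{The Bethe roots near $q=0$}\label{s:small}

\begin{lem}\label{l:zero}
At $q=0$ the system \eqref{e:log} is linear and invertible. Its solution is $\ph^k_j=2\pi I^k_j/n_k$.
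\end{lem}
\begin{proof}
Put $\sigma_k=\sum_j\ph^k_j$, so that $\sigma_0=\sigma_N=0$. The system reads
$$
n_k\ph^k_j+\sigma_k-\sigma_{k-1}-\sigma_{k+1}=2\pi I^k_j .
$$
Summing over $j$ gives $2\sigma_k=\sigma_{k-1}+\sigma_{k+1}$. So all $\sigma_k$ vanish, and the solution is unique.
\end{proof}

By the implicit function theorem this solution extends to a locally unique analytic family $\ph(q)$ near $q=0$, which is real for real $q$. We call it the \emph{initial branch}. Uniqueness gives the symmetry
\begin{equation}\label{e:sym}
\ph^k_{n_k+1-j}=-\ph^k_j .
\end{equation}

\begin{prop}\label{p:small}
On the initial branch, for small $q>0$, we have $T(u)W=\Lambda(u)W$, and $W$ is a nonzero multiple of $\Omega_q$.
\end{prop}
\begin{proof}
The implicit function theorem also lets us move the $\ph^0_j$ to small distinct real values. Proposition \ref{p:eigen} applies to the perturbed solution. Letting the perturbation tend to zero gives $T(u)W=\Lambda(u)W$. By Lemma \ref{l:rotate} and \eqref{e:sym} we have $\Pi W=W$.

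Let $w^\circ=(N\cdots21)^M$. We claim that $W_{w^\circ}\neq0$ at $q=0$. There the weight \eqref{e:U} is a monomial divided by one Vandermonde determinant for each level. The exponent of $x^k_i$ is
$$
n_k-1+\#\{j<i\mid w_j=k\text{ or }w_j\ge k+2\}.
$$
For $w=w^\circ$ the last term takes the values $0,1,\dots,n_k-1$ as $i$ runs through $A_k$. Summing over fillings therefore cancels each Vandermonde determinant, and
$$
W_{w^\circ}=\pm\prod_{k=1}^{N-1}\prod_{x\in X_k}x^{n_k-1}\ne0 .
$$

The matrix $K_0$ is diagonal, and counts the $j\in\Z/L$ with $w_j>w_{j+1}$. No letter $1$ contributes, so this number is at most $L-M$. If equality holds, the cyclic word consists of $M$ strictly decreasing runs, and each of them must contain every letter. So the top eigenspace of $K_0$ is spanned by the $N$ rotations of $w^\circ$. As $\Omega_q$ is positive and $\Pi$-invariant, it tends to $N^{-1/2}$ times their sum when $q\to0$. Hence $\langle\Omega_q,W\rangle$ has a nonzero limit.

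By Lemma \ref{l:T}, $W$ is an eigenvector of the symmetric matrix $K_q$. For small $q$ it is not orthogonal to $\Omega_q$, so its eigenvalue is the simple eigenvalue $\varepsilon(q)$.
\end{proof}

\section{Proof of Theorem \ref{t:finite}(1)}\label{s:oval}

Write $x=(e^{i\ph^k_j})$ for the tuple of all roots. Near $q=0$, $x=x(0)$, the rational equations \eqref{e:BE} are equivalent to \eqref{e:log}. So the initial branch is an open piece of an irreducible algebraic curve in the variables $(q,x)$. Let $\Sigma$ be the smooth projective model of this curve. It is a compact Riemann surface, on which $q$ and the roots are meromorphic functions satisfying \eqref{e:BE}. The initial branch is a neighbourhood of a point $o\in\Sigma$, and $q$ is a local coordinate at $o$.

The map $(q,x)\mapsto(\bar q,1/\bar x)$ fixes the real part of the initial branch. It therefore preserves the curve, and lifts to an antiholomorphic involution of $\Sigma$. The fixed set of such an involution is a disjoint union of circles. Let $\mathcal O$ be the circle through $o$. On $\mathcal O$ the function $q$ is real or infinite, and every root has modulus $1$.

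Parametrize $\mathcal O$ by $\tau\in[0,1]$, injectively on $[0,1)$, so that both endpoints map to $o$ and $q$ is initially increasing. Lift the roots to continuous real functions $\ph^k_j(\tau)$ which start on the initial branch. Since $q<0$ for $\tau$ just below $1$, there is a first $\tau_*>0$ with $q(\tau_*)\in\{0,1\}$, and $\tau_*<1$.

\begin{lem}\label{l:oval}
For $0\le\tau<\tau_*$, the tuple $\ph(\tau)$ is an ordered solution of \eqref{e:log} with all $|\ph^k_j|<\pi$. Moreover $q(\tau_*)=1$.
\end{lem}
\begin{proof}
For $0\le q<1$ the equations \eqref{e:BE} have no poles on the unit circle. So the two sides of \eqref{e:log} differ by a continuous function of $\tau$ with values in $2\pi\Z$, which vanishes at $\tau=0$. Thus \eqref{e:log} holds. The symmetry \eqref{e:sym} persists for the same reason, since its exponential is an identity on $\Sigma$.

The solution is ordered at $\tau=0$. An equality $\ph^k_j=\ph^k_{j+1}$ is impossible, as it would give $I^k_j=I^k_{j+1}$. If $\ph^k_{n_k}=\pi$ then $\ph^k_1=-\pi$, and subtracting the two equations gives $2\pi n_k=2\pi(n_k-1)$. So the inequalities persist.

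Suppose that $q(\tau_*)=0$. Then \eqref{e:log} holds at $\tau_*$ too, and $\ph(\tau_*)=\ph(0)$ by Lemma \ref{l:zero}. By local uniqueness, for every $\tau$ slightly below $\tau_*$ there is a $\tau'$ slightly above $0$ with the same $(q,x)$. The map from $\Sigma$ to the curve is injective outside a finite set. This contradicts the injectivity of the parametrization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}(1)]
The entries of $W$ are meromorphic functions on $\Sigma$. By Proposition \ref{p:small} they do not all vanish identically, and $T(u)W=\Lambda(u)W$ holds on an arc, hence on $\Sigma$. Near any point of $\Sigma$ we may divide $W$ by a power of a local coordinate to obtain a nowhere vanishing holomorphic vector. So for each $\tau\in(0,\tau_*)$ there is a vector $W_\tau\neq0$ with $T(u)W_\tau=\Lambda(u)W_\tau$ for all $u$.

By Lemma \ref{l:T}, $W_\tau$ is an eigenvector of $K_{q(\tau)}$ with eigenvalue
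$$
e(\tau)=Lq^2+(1-q^2)\,\frac{\Lambda'(1)}{\Lambda(1)} .
$$
The terms $\Lambda_k$ with $k\ge2$ vanish to order $L\ge2$ at $u=1$. Differentiating $\Lambda_1$ shows that $e(\tau)$ is the right hand side of \eqref{e:energy}.

Consider the set of $\tau\in(0,\tau_*)$ with $e(\tau)=\varepsilon(q(\tau))$. It is closed by continuity. It is open, because $e(\tau)$ is always an eigenvalue and $\varepsilon(q)$ is a simple one. It contains all small $\tau$ by Proposition \ref{p:small}. So it is the whole interval, and $W_\tau$ is always a multiple of $\Omega_{q(\tau)}$. By Lemma \ref{l:oval}, $q(\tau)$ takes every value in $(0,1)$.
\end{proof}

\section{Proof of Theorem \ref{t:finite}(2)}\label{s:isotropic}

Take the solutions just constructed, and write $q=e^{-\gamma}$ and $\ph^k_j=2\gamma\la^k_j$. Choose a sequence $\gamma\to0$ along which each $\la^k_j$ converges in $[-\infty,\infty]$. Let $Y_k$ be the list of finite limits of level $k$, and let $m_k\le n_k$ be its length. Thus $m_0=L$ and $m_N=0$. We shall show that $m_k=n_k$.

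Put $u=q^{-2s}$, and let $x=e^{2i\gamma\la}$ be a root. If $\la$ stays bounded, then
$$
1-q^au/x=2\gamma\bigl(\tfrac a2-s+i\la\bigr)+O(\gamma^2).
$$
If $|\la|\to\infty$, then $|1-x|/\gamma\ge4|\la|/\pi\to\infty$, since $|2\gamma\la|<\pi$. In that case each quotient $(1-q^au/x)/(1-q^bu/x)$ tends to $1$. Hence, for all but finitely many $s$, the number $(1-q^2)^{-L}\Lambda(u)$ tends to $\hat\Lambda(s)$, defined by \eqref{e:Lhat} with these lists $Y_k$. It follows that $\hat T(s)\Omega_1=\hat\Lambda(s)\Omega_1$. By Lemma \ref{l:singlet}(1),
\begin{equation}\label{e:tL}
t(s)\,J\Omega_1=\bigl(\hat\Lambda_1(s)+\dots+\hat\Lambda_N(s)\bigr)J\Omega_1 .
\end{equation}

We compare the coefficients of $(-s)^{L-2}$ in the expansions at $s=\infty$. In $t(s)$ this coefficient is $\sum_{i<j}P_{ij}$. By Lemma \ref{l:singlet}(2) and Schur--Weyl duality, it acts on $J\Omega_1$ by the sum of the contents of a rectangle with $N$ rows and $M$ columns. This sum is $L(M-N)/2$.

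On the right of \eqref{e:tL}, the terms involving $\frac k2+i\la$ with $\la\in Y_k$ cancel between $\hat\Lambda_k$ and $\hat\Lambda_{k+1}$. What remains is
$$
\sum_{k=1}^N\Bigl(\binom{m_{k-1}}2+\binom{m_k}2-m_{k-1}m_k\Bigr)
=\frac12\sum_{k=1}^N(m_{k-1}-m_k)^2-\frac L2-\sum_{k=1}^{N-1}m_k .
$$
The differences $m_{k-1}-m_k$ add up to $L$, so the sum of their squares is at least $NM^2$. The whole expression is therefore at least
$$
\frac{L(M-N)}2+\sum_{k=1}^{N-1}(n_k-m_k).
$$
Hence $m_k=n_k$ for all $k$, and every limit is finite.

For bounded $\la$ we have $\theta_q(2\gamma\la)\to\Theta_1(\la)$ and $\theta_{q^2}(2\gamma\la)\to\Theta_2(\la)$ uniformly. So the limits solve \eqref{e:rat}. They increase weakly with $j$, and then strictly because the $I^k_j$ are distinct. Finally \eqref{e:energy} gives $\varepsilon(1)=\sum_j\bigl((\la^1_j)^2+\frac14\bigr)^{-1}$, and $E_L=L-\varepsilon(1)$. \qed

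\section{Proof of Theorem \ref{t:limit}}\label{s:cond}

Let $\mu^L_k=L^{-1}\sum_{\la\in Y_k}\delta_\la$ for $0\le k\le N$. Its mass is $\nu_k=(N-k)/N$. Pass to a subsequence along which each $\mu_k^L$ converges weakly to a measure $\mu_k$ on $[-\infty,\infty]$. Thus $\mu_0=\delta_0$ and $\mu_N=0$. It suffices to identify the $\mu_k$.

\begin{lem}\label{l:tight}
The measures $\mu_k$ give no mass to $\pm\infty$.
\end{lem}
\begin{proof}
Let $\alpha_k=\mu_k(\{+\infty\})$, so that $\alpha_0=\alpha_N=0$. Choose $y>0$ which is not an atom of any $\mu_k$, and add the equations \eqref{e:rat} for all roots greater than $y$, of all levels. Since $\Theta_1$ and $\Theta_2$ are odd, the terms in which both roots exceed $y$ cancel. If $d_k$ roots of level $k$ exceed $y$, then they are the last $d_k$, and the right hand sides add up to $\pi\sum_kd_k(n_k-d_k)$.

Divide by $\pi L^2$, let $L\to\infty$, and then let $y\to\infty$. As $\Theta_m(+\infty)=\pi$, we obtain
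$$
\sum_{k=1}^{N-1}\alpha_k\bigl((2\nu_k-\alpha_{k-1}-\alpha_{k+1})-(\nu_k-\alpha_k)\bigr)=\sum_{k=1}^{N-1}\alpha_k(\nu_k-\alpha_k).
$$
This says that $\sum_{k=1}^N(\alpha_k-\alpha_{k-1})^2=0$. So all $\alpha_k$ vanish. The argument at $-\infty$ is the same.
\end{proof}

Let $a_m=\Theta_m'/2\pi$ and $g(\la)=1/(2\cosh\pi\la)$. These functions are positive, with Fourier transforms $e^{-m|\omega|/2}$ and $1/(2\cosh(\omega/2))$. The function $b=g*a_1$ is positive with integral $\frac12$, and
\begin{equation}\label{e:kernels}
g*(\delta_0+a_2)=a_1,\qquad b*(\delta_0+a_2)=a_2 .
\end{equation}

\begin{lem}\label{l:noholes}
For $1\le k\le N-1$ we have $\mu_k=g*(\mu_{k-1}+\mu_{k+1})$.
\end{lem}
\begin{proof}
Put $\sigma=\mu_{k-1}+\mu_{k+1}$ and $f=a_1*\sigma-a_2*\mu_k$. Define $f^L$ in the same way from the measures $\mu^L$. The $f^L$ are uniformly bounded and converge pointwise to $f$. By \eqref{e:rat},
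$$
\int_{\la^k_i}^{\la^k_j}f^L(\la)\,d\la=\frac{j-i}L .
$$
So neighbouring roots are at least a constant times $1/L$ apart, and $\mu_k$ has a bounded density, which we also denote by $\mu_k$. Approximating by roots, we see that $\int_y^{y'}(f-\mu_k)=0$ for any two points $y,y'$ of the support of $\mu_k$.

Thus the integrable function $h=f-\mu_k$ has a Lipschitz primitive which is constant on that support. Hence $h=0$ almost everywhere on the support. On its complement $D$ we have $h=f$.

Substituting $\mu_k=f-h$ in the definition of $f$ gives $(\delta_0+a_2)*f=a_1*\sigma+a_2*h$. By \eqref{e:kernels} this means $f=g*\sigma+b*h$. Therefore
$$
h=\mathbf 1_D\,(g*\sigma+b*h).
$$
Since $g*\sigma\ge0$, the negative part of $h$ satisfies $h_-\le b*h_-$. Integrating gives $\int h_-\le\frac12\int h_-$, so $h\ge0$. But $\int h=\nu_{k-1}+\nu_{k+1}-2\nu_k=0$ by Lemma \ref{l:tight}. Hence $h=0$, and $\mu_k=f=g*\sigma$.
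\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
By Lemma \ref{l:noholes} the Fourier transforms satisfy
$$
2\cosh(\omega/2)\,\hat\mu_k=\hat\mu_{k-1}+\hat\mu_{k+1},\qquad \hat\mu_0=1,\quad\hat\mu_N=0 .
$$
The only solution is $\hat\mu_k=\sinh((N-k)\omega/2)/\sinh(N\omega/2)$, which is the Fourier transform of $\rho_k$. This proves the first assertion. Note that
\begin{equation}\label{e:rho1}
e^{-\omega/2}\hat\rho_1(\omega)=\frac{e^{-\omega}-e^{-N\omega}}{1-e^{-N\omega}}\qquad(\omega>0).
\end{equation}
For $L$ divisible by $N$, Theorem \ref{t:finite}(2) now gives
$$
\lim\frac{E_L}L=1-2\pi\int a_1\rho_1=1-2\int_0^\infty\frac{e^{-\omega}-e^{-N\omega}}{1-e^{-N\omega}}\,d\omega .
$$
This is \eqref{e:Suth}. For general $L$ let $L'=N\lfloor L/N\rfloor$. Then $H_L-H_{L'}\otimes1$ is a signed sum of at most $N+1$ transpositions, so $|E_L-E_{L'}|\le N+1$.
\end{proof}

\section{Proofs of Theorem \ref{t:free} and Corollary \ref{c:Baxter}}\label{s:free}

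Let $\mathcal S$ be the strip $0\le\Re s\le N/2$. The function $\kappa$ is holomorphic and nonzero on $\mathcal S$, and $|\kappa(s)|\sim|s|$ at infinity by Stirling's formula. From $\Gamma(\bar z)=\overline{\Gamma(z)}$ and $\Gamma(1+z)=z\Gamma(z)$ we get
$$
|\kappa(s)|=|1-s|\quad\text{if }\Re s=0,\qquad |\kappa(s)|=|s|\quad\text{if }\Re s=N/2 .
$$

\begin{lem}\label{l:upper}
For $0\le s\le1$ we have $Z_{m,n}(s)\le N^{2(m+n)}\kappa(s)^{mn}$. For $s\in\mathcal S$, the eigenvalue of Theorem \ref{t:finite}(2) satisfies $|\hat\Lambda(s)|\le N|\kappa(s)|^L$.
\end{lem}
\begin{proof}
If $\Re s=0$, then $(P-s)/\kappa(s)$ is unitary. The transpose of $P$ in one factor is Hermitian with eigenvalues $0$ and $N$. So if $\Re s=N/2$, the partial transpose of $(P-s)/\kappa(s)$ is unitary.

Attach a copy of $\C^N$ to each horizontal and each vertical line of the block. Let $\mathbf R(s)$ be the product of the operators $P-s$ over the vertices, each vertex acting after those to its left and below it. Transposing $\mathbf R$ in all the horizontal factors replaces each $P-s$ by its partial transpose, and reverses the order within each row. So on either boundary line of $\mathcal S$, the matrix $\mathbf R/\kappa^{mn}$ or this transpose of it is unitary, and its entries have modulus at most $1$. The entries are bounded and holomorphic on $\mathcal S$. By the Phragm\'en--Lindel\"of principle they have modulus at most $1$ throughout.

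The partition function with fixed boundary colours is an entry of a product of operators $(1-s)+sE$, acting on neighbouring letters in words of length $m+n$. By \eqref{e:gauge} it equals an entry of $\mathbf R(s)$ up to sign. Summing over the $N^{2(m+n)}$ boundary conditions gives the first bound.

For a single row, $t(s)$ is the sum of the $N$ diagonal blocks of $\mathbf R(s)$, and also of its partial transpose. So $\|t(s)\|\le N|\kappa(s)|^L$ on the boundary of $\mathcal S$. The polynomial $\pm\hat\Lambda(s)$ is an eigenvalue of $t(s)$, and we apply the Phragm\'en--Lindel\"of principle to $\hat\Lambda/\kappa^L$.
\end{proof}

\begin{lem}\label{l:smalls}
For $0<s<1/26$ we have $L^{-1}\log|\hat\Lambda(s)|\to\log\kappa(s)$ as $M\to\infty$.
\end{lem}
\begin{proof}
For $k\ge2$, each of the at most $2L$ bracketed factors in \eqref{e:Lhat} has modulus at most $5$. So $|\hat\Lambda_k(s)|\le(25s)^L$. On the other hand
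$$
|\hat\Lambda_1(s)|=(1-s)^L\prod_{\la\in Y_1}\Bigl|\frac{\frac12+s+i\la}{\frac12-s+i\la}\Bigr|\ge(1-s)^L ,
$$
so this term dominates. By Theorem \ref{t:limit} the limit exists and equals
$$
\log(1-s)+\int_0^\infty e^{-\omega/2}\hat\rho_1(\omega)\,\frac{e^{s\omega}-e^{-s\omega}}{\omega}\,d\omega .
$$
Expand \eqref{e:rho1} in a geometric series and integrate term by term. The exponential of the limit is
$$
(1-s)\prod_{l\ge0}\frac{(lN+1+s)(lN+N-s)}{(lN+1-s)(lN+N+s)}=\kappa(s).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:free}]
It remains to prove the lower bound. Let $\mathcal I\subset(0,1)$ be a closed interval of positive length, and choose $s_0>0$ smaller than $1/26$ and than $\min\mathcal I$. The function $F_L=\hat\Lambda/(N\kappa^L)$ is holomorphic on $\mathcal S$, and $|F_L|\le1$ by Lemma \ref{l:upper}. Let $\beta>0$ be the harmonic measure of $\mathcal I$ in $\mathcal S\setminus\mathcal I$, seen from $s_0$. Since $\log|F_L|$ is subharmonic,
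$$
\log|F_L(s_0)|\le\beta\max_{\mathcal I}\log|F_L| .
$$
The left hand side is $o(L)$ by Lemma \ref{l:smalls}. So there are points $s_L\in\mathcal I$ with $|\hat\Lambda(s_L)|\ge\kappa(s_L)^Le^{-o(L)}$.

For $s\in[0,1]$ the matrix $\hat T(s)$ is nonnegative. Hence $|\hat\Lambda(s)|^L$ is at most the sum of the entries of $\hat T(s)^L$, which is at most $Z_{L,L}(s)$. Cut the $L\times L$ block into $m\times n$ blocks and $O(L)$ single vertices. Colouring the pieces independently can only increase the partition function, so
$$
\kappa(s_L)^{L^2}e^{-o(L^2)}\le Z_{L,L}(s_L)\le Z_{m,n}(s_L)^{\lfloor L/m\rfloor\lfloor L/n\rfloor}\,e^{O(L)} .
$$
Thus $Z_{m,n}(s)\ge\kappa(s)^{mn}$ at any limit point $s\in\mathcal I$ of the $s_L$. As $\mathcal I$ was arbitrary, the inequality holds on a dense subset of $[0,1]$. Both sides are continuous, so it holds everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Baxter}]
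We use Tait's correspondence, as in \cite{Bax70}. Take the four colours to be the elements of $(\Z/2)^2$, and label each edge of the graph by the difference of the colours of its endpoints. This is a four-to-one map from proper colourings onto the labellings by nonzero elements in which the labels of each triangle sum to zero.

Consider one unit square. Its diagonal can be labelled, and then in only one way, exactly when the left and bottom sides have different labels and the top and right sides carry the same two labels. These are the configurations of weight $1$ in \eqref{e:weights} for $N=3$ and $s=1$, and all others have weight $0$. So $C_n=4Z_{n,n}(1)$. For $N=3$ we have
$$
\kappa(1)=\frac{\Gamma(1/3)}{\Gamma(2/3)^2}=\frac{3\,\Gamma(1/3)^3}{4\pi^2},
$$
and the corollary follows from Theorem \ref{t:free}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} I.~Affleck and E.~H.~Lieb, \emph{A proof of part of Haldane's conjecture on spin chains}, Lett. Math. Phys. 12 (1986), 57--69.

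\bibitem{BVV} O.~Babelon, H.~J.~de Vega, and C.-M.~Viallet, \emph{Exact solution of the $Z_{n+1}\times Z_{n+1}$ symmetric generalization of the XXZ model}, Nuclear Phys. B 200 (1982), 266--280.

\bibitem{Bax70} R.~J.~Baxter, \emph{Colorings of a hexagonal lattice}, J. Math. Phys. 11 (1970), 784--789.

\bibitem{Bax82} R.~J.~Baxter, \emph{Exactly solved models in statistical mechanics}, Academic Press, London, 1982.

\bibitem{BT} B.~Buffoni and J.~Toland, \emph{Analytic theory of global bifurcation}, Princeton University Press, 2003.

\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu, and V.~Tassion, \emph{Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 1363--1413.

\bibitem{DKKMT} H.~Duminil-Copin, K.~K.~Kozlowski, D.~Krachun, I.~Manolescu, and T.~Tikhonovskaia, \emph{On the six-vertex model's free energy}, Comm. Math. Phys. 395 (2022), 1383--1430.

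\bibitem{Gol} P.~S.~Goldbaum, \emph{Existence of solutions to the Bethe ansatz equations for the 1D Hubbard model: finite lattice and thermodynamic limit}, Comm. Math. Phys. 258 (2005), 317--337.

\bibitem{Koz} K.~K.~Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Comm. Math. Phys. 357 (2018), 1009--1069.

\bibitem{KR} P.~P.~Kulish and N.~Yu.~Reshetikhin, \emph{Diagonalisation of $GL(N)$ invariant transfer matrices and quantum $N$-wave system (Lee model)}, J. Phys. A 16 (1983), L591--L596.

\bibitem{LR} T.~Lam and K.~Rietsch, \emph{Total positivity, Schubert positivity, and geometric Satake}, J. Algebra 460 (2016), 284--319.

\bibitem{LM} E.~Lieb and D.~Mattis, \emph{Ordering energy levels of interacting spin systems}, J. Math. Phys. 3 (1962), 749--751.

\bibitem{MTV} E.~Mukhin, V.~Tarasov, and A.~Varchenko, \emph{Spaces of quasi-exponentials and representations of the Yangian $Y(\mathfrak{gl}_N)$}, Transform. Groups 19 (2014), 861--885.

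\bibitem{PS} J.~H.~H.~Perk and C.~L.~Schultz, \emph{New families of commuting transfer matrices in $q$-state vertex models}, Phys. Lett. A 84 (1981), 407--410.

\bibitem{Rie} K.~Rietsch, \emph{Totally positive Toeplitz matrices and quantum cohomology of partial flag varieties}, J. Amer. Math. Soc. 16 (2003), 363--392.

\bibitem{Str} Yu.~G.~Stroganov, \emph{A new calculation method for partition functions in some lattice models}, Phys. Lett. A 74 (1979), 116--118.

\bibitem{Sut} B.~Sutherland, \emph{Model for a multicomponent quantum system}, Phys. Rev. B 12 (1975), 3795--3805.

\bibitem{TV} V.~Tarasov and A.~Varchenko, \emph{Combinatorial formulae for nested Bethe vectors}, SIGMA 9 (2013), Paper 048.

\bibitem{Yang} C.~N.~Yang, \emph{Some exact results for the many-body problem in one dimension with repulsive delta-function interaction}, Phys. Rev. Lett. 19 (1967), 1312--1315.

\bibitem{YY} C.~N.~Yang and C.~P.~Yang, \emph{One-dimensional chain of anisotropic spin-spin interactions. I, II}, Phys. Rev. 150 (1966), 321--327, 327--339.

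\end{thebibliography}

\end{document}
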